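# Dislocations and the divergence of the topological susceptibility of the two-dimensional O(3) model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nearest-neighbour O(3) model on the square lattice with the Berg–Lüscher topological charge. We prove that the infinite-volume topological susceptibility equals $\exp(-S_*\beta+o(\beta))$ as $\beta\to\infty$, where $S_*<6.59$ is the least action of a lattice configuration with non-zero charge. We also prove that, in units of the correlation length, the susceptibility diverges exponentially in $\beta$. This confirms the dislocation picture proposed by Berg (1981) and Lüscher (1982).

**Contents.** 1. Introduction. 2. Notations and preliminary lemmas. 3. Block spins. 4. Exponential rate. 5. Continuum limit.

## 1. Introduction

### 1.1. Topological susceptibility

Let $L\ge4$ be even and let $\mathbb T_L=(\mathbb Z/L\mathbb Z)^2$. The lattice O(3) model at inverse temperature $\beta$ is the probability measure on $(S^2)^{\mathbb T_L}$ given by

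$$d\mu_L=Z^{-1}e^{-\beta S(\sigma)}\prod_x d\sigma_x,\qquad S(\sigma)=\frac12\sum_{\{x,y\}\text{ edge}}|\sigma_x-\sigma_y|^2 .$$

Here $d\sigma_x$ is the uniform probability measure on $S^2$.

Berg and Lüscher [BL] defined a topological charge for such configurations. Cut each unit square along the diagonal joining its two even vertices, and let $u$ be the $\mathbb R^3$-valued piecewise affine interpolation of $\sigma$. We call $\sigma$ *exceptional* if $u$ vanishes somewhere, which has probability zero. Otherwise the charge is

$$Q(\sigma)=\deg(u/|u|)\in\mathbb Z .$$

Equivalently, $4\pi Q$ is the sum of the signed areas of the spherical triangles spanned by the spins. The topological susceptibility is $\chi_L=L^{-2}\,\mathbb E_{\mu_L}Q^2$. We set

$$\underline\chi(\beta)=\liminf_{L\to\infty}\chi_L,\qquad \overline\chi(\beta)=\limsup_{L\to\infty}\chi_L .$$

Polyakov [Po] predicted that the correlation length $\xi$ is $e^{2\pi\beta+o(\beta)}$. If $\chi\xi^2$ had a finite non-zero continuum limit, then $\chi$ would be $e^{-4\pi\beta+o(\beta)}$, in agreement with the action $4\pi$ of a continuum instanton. The simulations in [BL] did not show this behaviour.

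Berg [Be] and Lüscher [Lü] attributed the discrepancy to *dislocations*: charged configurations of the size of one lattice spacing whose action is well below $4\pi$. Let $\mathcal F$ be the set of non-exceptional configurations on $\mathbb Z^2$ that are constant outside a finite set, and put

$$S_*=\inf\{S(\sigma):\sigma\in\mathcal F,\ Q(\sigma)\ne0\}. \tag{1.1}$$

Their dilute gas argument makes two predictions:

- the susceptibility decays like $e^{-S_*\beta}$;
- the product $\chi\xi^2$ diverges exponentially, so that the susceptibility has no continuum limit.

The question has since been studied with many actions and charges [BBHN, DFP, BGPW, B+, BDM], and the same mechanism has been proposed for lattice gauge theories. The evidence is numerical or semiclassical; see the introduction of [BGPW]. On the rigorous side, exponential decay of spin correlations was recently proved by Ding, Huang, and Yang [DHY], and a massive continuum limit is constructed in [OA]. We do not use these results. We are not aware of an earlier proof of either prediction.

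On a fixed torus the first prediction is a matter of Laplace asymptotics. The difficulty is that $L\to\infty$ first. The spins are disordered at large distances, and instantons of exponentially large size are no longer rare. Their contribution, and the correlations between distant charges, must be bounded with a precision better than $e^{-S_*\beta}$.

### 1.2. Main results

Our first result gives the exponential rate.

**Theorem 1.1 (exponential rate).** *We have $0<S_*<6.59$ and*

$$\lim_{\beta\to\infty}\frac1\beta\log\underline\chi(\beta)=\lim_{\beta\to\infty}\frac1\beta\log\overline\chi(\beta)=-S_* .$$

The upper bound is proved in Subsection 4.1 and the lower bound in Subsection 4.2.

A *periodic state* is a weak limit $\mu$ of the measures $\mu_L$ along a sequence $L\to\infty$. Its correlation length $\xi\in(0,\infty]$ is defined by

$$\xi^{-1}=-\lim_{n\to\infty}\frac1n\log\mathbb E_\mu[\sigma_0\cdot\sigma_{(n,0)}].$$

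**Theorem 1.2 (divergence in the continuum limit).** *For any choice of periodic states,*

$$\liminf_{\beta\to\infty}\frac1\beta\log\big(\underline\chi\,\xi^2\big)\ \ge\ 2\pi(\sqrt5-1)-S_*\ >\ 1.17 .$$

**Remark 1.3.** (i) The minimal action is usually quoted as $6.69\approx0.53\cdot4\pi$; see [Lü, DFP]. Lemma 2.6 shows that the infimum (1.1) is slightly smaller. We do not determine its exact value.

(ii) The proof shows that the susceptibility is carried by the lattice scale. After smoothing the field over a fixed number of lattice spacings, it drops below $e^{-7.5\beta}$; see (4.3).

(iii) The lower bound in Theorem 1.1, the bound $S_*<6.59$, and Theorem 1.2 hold with the same proofs when all diagonals are parallel. The upper bound uses the reflection symmetry of our triangulation.

(iv) The constant in Theorem 1.2 is not expected to be optimal, since Polyakov's prediction would replace $2\pi(\sqrt5-1)$ by $4\pi$. We do not address the logarithmic divergence predicted for actions without dislocations [BBHN].

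To prove the upper bound, we smooth the field with the heat kernel. The charge can change only when the smoothed field passes through zero. Reflection positivity makes distant charge densities negatively correlated, a fact familiar in lattice field theory [Se]. It therefore suffices to bound the probability of a zero at each scale, up to the scale $e^{S_*\beta/2}$.

The infrared bound of Fröhlich, Simon, and Spencer [FSS] only reaches the scale $e^{2\pi\beta/3}$. We go further by extending their reflection argument from translations to general contractions. This gives a form of Gaussian domination in which only the directions tangent to the sphere fluctuate. The gain is analogous to the double commutator in the quantum bound of Dyson, Lieb, and Simon [DLS]. We combine it with the entropy inequality and a maximum principle for a martingale indexed by scale.

## 2. Notations and preliminary lemmas

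### 2.1. Notations

We write $C,c>0$ for constants independent of $\beta$ and $L$. The symbol $\mu$ always denotes a periodic state, and all estimates are uniform in its choice. Let $\Lambda_R=\{x:|x|_\infty\le R\}$. The action of $\sigma$ *in* a set is the part of $S(\sigma)$ coming from edges with both ends in that set. For matrices we write $A:B=\operatorname{tr}(AB^T)$.

Edges $\ell=(x,x')$ are oriented in the positive coordinate directions. We set $\nabla_\ell\sigma=\sigma_{x'}-\sigma_x$ and $\bar\sigma_\ell=\frac12(\sigma_x+\sigma_{x'})$. Let $D_\ell$ be the union of the two triangles that have $\ell$ as a side. The sets $D_\ell$ with $\ell$ in direction $i$ have area one and tile the plane, and $\partial_iu=\nabla_\ell\sigma$ on $D_\ell$. We have

$$\int|\nabla u|^2=2S(\sigma),\qquad |\nabla u|\le2\sqrt2,\qquad 0\le1-|u|^2\le|\nabla u|^2 .$$

Let $P_t$ be convolution with $p_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$. The block spin and its gradient covariance are

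$$m_t=P_tu,\qquad \Gamma_t=\sum_{i=1}^2\partial_im_t\otimes\partial_im_t .$$

Note that $|\nabla m_t|\le Ct^{-1/2}$. For $0\le t\le T$, put

$$V_{t,T}=P_{T-t}|m_t|^2-|m_T|^2=\int_t^TP_{T-\tau}|\nabla m_\tau|^2\,d\tau .$$

Since $|\nabla m_\tau|^2\le P_\tau|\nabla u|^2$, we have

$$1-|m_T|^2\le2P_T|\nabla u|^2+V_{1,T}\qquad(T\ge1). \tag{2.1}$$

We also need the Poincaré inequality

$$P_tf^2-(P_tf)^2\le\frac1{2\pi e}\int_{\mathbb R^2}|\nabla f|^2 \tag{2.2}$$

for bounded Lipschitz $f$. The Laplacian on $S^2$ has spectral gap $2$. By stereographic projection, the variance of $f$ under the density $\pi^{-1}(1+|x|^2)^{-2}$ is therefore at most $(8\pi)^{-1}\int|\nabla f|^2$. The function $p_{1/2}$ is at most $4/e$ times this density, and (2.2) follows by scaling.

### 2.2. Gaussian domination

For $y\in\mathbb R^3$, let $\varphi_y(z)=(2\beta/\pi)^{3/4}e^{-\beta|z-y|^2}$. In the real space $L^2(\mathbb R^3)$,

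$$\langle\varphi_y,\varphi_{y'}\rangle=k(y,y'):=e^{-\frac\beta2|y-y'|^2}.$$

The first lemma follows the reflection argument of [FSS, FILS].

**Lemma 2.1.** *For each edge $\ell$ of $\mathbb T_L$, let $U_\ell$ be a contraction on $L^2(\mathbb R^3)$. Put*

$$Z(U)=\int\prod_{\ell=(x,x')}\langle\varphi_{\sigma_x},U_\ell\varphi_{\sigma_{x'}}\rangle\prod_xd\sigma_x .$$

*Then $|Z(U)|\le Z(I)=Z$.*

*Proof.* Consider all assignments to the edges of operators from the finite set $\{I\}\cup\{U_\ell,U_\ell^*\}_\ell$. Among those maximizing $|Z|$, choose an assignment $U$ with the largest number of identities. Suppose that some edge does not carry $I$.

Cut the torus into two halves along a pair of opposite lines that bisect edges, one of which is this edge. Integrating over each half gives $Z(U)=\langle\Psi_+,\mathbf U\Psi_-\rangle$. Here $\Psi_\pm\in L^2(\mathbb R^3)^{\otimes2L}$, and $\mathbf U$ is a tensor product of contractions.

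Let $U^\pm$ be obtained by reflecting one half onto the other, taking adjoints when an orientation is reversed, and putting $I$ on the cut edges. Then $\|\Psi_\pm\|^2=Z(U^\pm)$. Hence $|Z(U)|^2\le Z(U^+)Z(U^-)$, and both $U^\pm$ are maximizers. One of them has more identities than $U$, a contradiction. ∎

Write $d=y'-y$ and $\bar y=\frac12(y+y')$. Given $h\in\mathbb R^3$, a translation $U$ gives

$$\langle\varphi_y,U\varphi_{y'}\rangle=k(y,y')\exp\big(\beta h\cdot d-\tfrac\beta2|h|^2\big). \tag{2.3}$$

For small $h$, we can remove the radial part of the quadratic cost.

**Lemma 2.2.** *Let $0<\delta\le1$, and let $\beta$ be large depending on $\delta$. If $|h|\le e^{-\delta\beta}$, there is a contraction $U$ such that, for all $y,y'\in S^2$,*

$$\langle\varphi_y,U\varphi_{y'}\rangle\ge k(y,y')\exp\Big(\beta h\cdot d-\frac\beta2\big((1+\delta)|h|^2-(h\cdot\bar y)^2\big)\Big).$$

*Proof.* Let $X(z)=(1+\frac1{4\beta})h-(h\cdot z)z$. The operator $B=X\cdot\nabla+\frac12\operatorname{div}X$ is skew-symmetric on the Schwartz class.

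The product $\varphi_y\varphi_{y'}$ is $k=k(y,y')$ times the density of $z=\bar y+G$, where $G$ is centred Gaussian with covariance $(4\beta)^{-1}I$. Put $\Xi=2\beta X(z)\cdot(z-\bar y)-\frac12\operatorname{div}X(z)$. Then

$$B\varphi_y=-(\Xi+\beta X\cdot d)\varphi_y,\qquad B\varphi_{y'}=-(\Xi-\beta X\cdot d)\varphi_{y'} .$$

Gaussian integration by parts gives $\mathbb E\,\Xi=0$. Moreover $\mathbb EX=h-(h\cdot\bar y)\bar y$ and $\bar y\cdot d=0$. With $a=\beta h\cdot d$, we obtain

$$\langle\varphi_y,B\varphi_{y'}\rangle=ka,\qquad \langle\varphi_y,B^2\varphi_{y'}\rangle=k\,\mathbb E\big[(\beta X\cdot d)^2-\Xi^2\big]\ge k(a^2-\mathbb E\,\Xi^2).$$

The difference $\Xi-2\beta X(\bar y)\cdot G$ has $L^2$-norm $O(|h|)$, and $|\bar y|\le1$. Hence

$$\mathbb E\,\Xi^2\le2b+C\sqrt\beta\,|h|^2,\qquad b:=\tfrac\beta2\big(|h|^2-(h\cdot\bar y)^2\big).$$

Let $A=B/2$. Since $\|(1+A)f\|=\|(1-A)f\|$, there is a contraction $U$ with $U(1-A)f=(1+A)f$ for all Schwartz $f$. Taking $f=\sum_{j<n}A^j\varphi_{y'}$ gives

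$$U\varphi_{y'}=\varphi_{y'}+2\sum_{j=1}^{n-1}A^j\varphi_{y'}+(1+U)A^n\varphi_{y'} .$$

Now $A^j\varphi_{y'}$ is $\varphi_{y'}$ times a polynomial of degree at most $3j$ with coefficients $O_j((\beta|h|)^j)$. Since $k\ge e^{-2\beta}$, it follows that

$$|\langle\varphi_y,A^j\varphi_{y'}\rangle|\le C_j(\beta|h|)^jk,\qquad \|A^n\varphi_{y'}\|\le C_n(\beta|h|)^ne^{2\beta}k .$$

Fix $n$ with $(n-2)\delta>2$. For large $\beta$, the terms with $j\ge3$ and the remainder contribute at most $|h|^2k$. Thus

$$k^{-1}\langle\varphi_y,U\varphi_{y'}\rangle\ge1+a+\tfrac12a^2-b-C\sqrt\beta\,|h|^2 .$$

On the other hand,

$$e^{a-b-\delta\beta|h|^2/2}\le1+a+\tfrac12a^2-b-\tfrac12\delta\beta|h|^2+C\beta^3|h|^3 .$$

Comparing the two bounds proves the lemma. ∎

For $g=(g_1,g_2)$ with $g_i:\mathbb R^2\to\mathbb R^3$, write $\langle g,\nabla u\rangle=\sum_i\int g_i\cdot\partial_iu$. Let $\mathcal P$ be the orthogonal projection onto gradient fields. It has symbol $\zeta\otimes\zeta/|\zeta|^2$ and is bounded on $L^4$. Define the matrix field

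$$W=(1+\delta+4|\nabla u|)I-u\otimes u,\qquad 0\le W\le14I .$$

**Lemma 2.3.** *For $g\in L^1\cap L^4$,*

$$\mathbb E_\mu\,e^{\beta\langle g,\nabla u\rangle}\le e^{\frac\beta2\|\mathcal Pg\|_2^2}. \tag{2.4}$$

*Moreover, for $\delta$ and $\beta$ as in Lemma 2.2,*

$$\mathbb E_\mu\exp\Big(\beta\langle g,\nabla u\rangle-\frac\beta2\sum_i\int(\mathcal Pg)_i\cdot W(\mathcal Pg)_i-\beta e^{2\delta\beta}\|\mathcal Pg\|_4^4\Big)\le1 . \tag{2.5}$$

*Proof.* Let $(h_\ell)$ be finitely supported. Apply Lemma 2.1, using Lemma 2.2 on the edges with $|h_\ell|\le e^{-\delta\beta}$ and (2.3) on the others. Letting $L\to\infty$ gives

$$\mathbb E_\mu\exp\sum_\ell\Big(\beta h_\ell\cdot\nabla_\ell\sigma-\frac\beta2\big((1+\delta)|h_\ell|^2-(h_\ell\cdot\bar\sigma_\ell)^2\big)-\beta e^{2\delta\beta}|h_\ell|^4\Big)\le1 .$$

Given a compactly supported field $H$, take $h_\ell=\int_{D_\ell}H_i$ for $\ell$ in direction $i$. On $D_\ell$ we have $|u-\bar\sigma_\ell|\le2|\nabla u|$, and hence

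$$0\le(1+\delta)I-\bar\sigma_\ell\otimes\bar\sigma_\ell\le W .$$

Jensen's inequality now gives (2.5) with both $g$ and $\mathcal Pg$ replaced by $H$.

For $g\in C_c^\infty$, take $H=\mathcal Pg$ multiplied by a smooth cutoff at radius $R$. The field $g-\mathcal Pg$ is divergence free and $O(|x|^{-2})$. Integration by parts therefore gives $\langle H,\nabla u\rangle=\langle g,\nabla u\rangle+O(R^{-1})$. Let $R\to\infty$, and then use the density of $C_c^\infty$ in $L^1\cap L^4$. This proves (2.5). Using (2.3) on every edge proves (2.4). ∎

### 2.3. Quadratic forms and entropy

Consider a quadratic form

$$\mathcal V(u)=\int\Big|\int g_\alpha\cdot\nabla u\,dx\Big|^2d\alpha,\qquad g_\alpha\in(L^1\cap L^4)(\mathbb R^2;\mathbb R^2).$$

We say that $\mathcal V$ has *type* $(\kappa,\mathsf t)$ if $\mathcal V(f)\le\kappa\|\nabla f\|_2^2$ for all $f\in C_c^\infty$, and $\int\|g_\alpha\|_2^2\,d\alpha\le\mathsf t$. Types add when forms are added. We use three examples, in which $w\ge0$.

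- $\int w|\nabla u|^2$ has type $(\|w\|_\infty,\,2\|w\|_1)$. Here the $g_\alpha$ are multiples of $\mathbf 1_{D_\ell}$ times the direction of $\ell$.
- $\int w|\nabla m_\tau|^2$ has type $(\|w\|_\infty,\,\|w\|_1/(2\pi\tau))$.
- $V_{t,T}(x)$ has type $(\frac1{2\pi e},\,\frac1{2\pi}\log\frac Tt)$, by (2.2).

Let $\mathcal H(\nu)$ be the relative entropy of a probability measure $\nu$ with respect to $\mu$. Recall the entropy inequality

$$\mathbb E_\nu F\le\mathcal H(\nu)+\log\mathbb E_\mu e^F. \tag{2.6}$$

**Lemma 2.4.** *If $\mathcal V$ has type $(\kappa,\mathsf t)$ and $0<\theta<1$, then*

$$\mathbb E_\mu\,e^{\frac{\theta\beta}{2\kappa}\mathcal V}\le\exp\frac{3\theta\,\mathsf t}{2\kappa(1-\theta)},\qquad \mathbb E_\nu\mathcal V\le\frac{2\kappa\,\mathcal H(\nu)}{\theta\beta}+\frac{3\mathsf t}{(1-\theta)\beta}.$$

*Proof.* Averaging $g_\alpha$ over the cells of a finite partition does not increase $\kappa$ or $\mathsf t$. By approximation, we may thus assume that there are finitely many $g_\alpha$.

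The Gram matrix $\mathsf G$ of the $\mathcal Pg_\alpha$ has norm at most $\kappa$ and trace at most $\mathsf t$. Linearize the square with independent standard Gaussian vectors in $\mathbb R^3$, and apply (2.4). This bounds the first expectation by $\det(1-\theta\mathsf G/\kappa)^{-3/2}$, which gives the first inequality. The second follows from (2.6). ∎

### 2.4. Odd observables

Call an observable *odd* if it changes sign under each of the lattice reflections $x_1\mapsto-x_1$ and $x_2\mapsto-x_2$. The charge $Q$ is odd.

**Lemma 2.5.** *Let $q$ be a bounded function of the spins in $\Lambda_R$, where $R\in\mathbb N$. Let $A$ be the sum of the translates of $q$ by $(2\mathbb Z/L\mathbb Z)^2$. If $A$ is odd, then*

$$\mathbb E_{\mu_L}A^2\le L^2R^2\,\mathbb E_{\mu_L}q^2 .$$

*Proof.* Antisymmetrizing $q$ under the two reflections does not change $A$ and does not increase $\mathbb Eq^2$. So we may assume that $q$ is odd.

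Let $a_j$ be the sum of the translates of $q$ centred in column $2j$. The reflection in column $j$ maps $a_j$ to $-a_0$. If $R\le j\le L/2-R$, then $a_j$ depends only on the columns $j,\dots,j+L/2$. Reflection positivity through sites [FILS] then gives $\mathbb Ea_0a_j\le0$.

At most $2R$ values of $j$ remain, so $\mathbb EA^2\le LR\,\mathbb Ea_0^2$. The same argument in the second direction gives $\mathbb Ea_0^2\le LR\,\mathbb Eq^2$. ∎

### 2.5. The minimal action

**Lemma 2.6.** *We have $0<S_*<6.59$.*

*Proof.* If $S(\sigma)$ is small, then $|u|\ge\frac12$ and $|Q|\le CS(\sigma)<1$. Hence $S_*>0$.

Let $\mathbf e=(1,0)$, and let $a$ be the potential kernel of simple random walk on $\mathbb Z^2$ [Sp]. It has the symmetries of the lattice and satisfies

$$\sum_{y\sim x}(a(y)-a(x))=4\cdot\mathbf 1_{x=0},\qquad a(0)=0,\quad a(\mathbf e)=1,\quad a(1,1)=\tfrac4\pi,\quad a(2,0)=4-\tfrac8\pi .$$

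The function $\phi(x)=a(x)-a(x-\mathbf e)$ is $O(|x|^{-1})$ and changes sign under $x\mapsto\mathbf e-x$. By the maximum principle, $|\phi|\le1$. Summation by parts gives $\sum_\ell(\nabla_\ell\phi)^2=8$. Its values at and near $\mathbf e$ are

$$\phi(\mathbf e)=1,\qquad \phi(2,0)=p:=3-\tfrac8\pi,\qquad \phi(1,\pm1)=q:=\tfrac4\pi-1 .$$

The edges not touching $\{0,\mathbf e\}$ therefore contribute $4-2(1-p)^2-4(1-q)^2<1.291$ to the sum of squares.

Let $\sigma=(\sin\vartheta,0,\cos\vartheta)$, where $\vartheta(0)=-\frac\pi2$, $\vartheta(\mathbf e)=\frac\pi2$, and $\vartheta=\frac43\phi$ elsewhere. We have $\sin\frac{4p}3>0.568$ and $\sin\frac{4q}3>0.356$. Using $1-\cos t\le t^2/2$ on the edges not touching $\{0,\mathbf e\}$, we get

$$S(\sigma)\le2+2\big(1-\sin\tfrac{4p}3\big)+4\big(1-\sin\tfrac{4q}3\big)+\tfrac89\cdot1.291<6.588 .$$

Cutting off $\phi$ smoothly at a large radius preserves this strict inequality.

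We now perturb $\sigma$ to make it charged. For small $\varepsilon>0$, set

$$\sigma_0=(-\cos\varepsilon,0,-\sin\varepsilon),\qquad \sigma_{\mathbf e}=(\cos\varepsilon,0,-\sin\varepsilon).$$

Tilt the spins at the third vertices of the triangles above and below the edge $[0,\mathbf e]$ so that their second components are $\varepsilon$ and $-\varepsilon$. The action stays below $6.59$. All spins other than $\sigma_0$ and $\sigma_{\mathbf e}$ have third component larger than $0.2$.

Suppose that $u(x)=(0,0,-z)$ with $z\ge0$. Then the vertices other than $0$ and $\mathbf e$ have total barycentric weight $O(\varepsilon)$ at $x$. The first component of $u$ vanishes, so $x$ lies in a triangle containing both $0$ and $\mathbf e$. The second component vanishes, so $x$ lies on $[0,\mathbf e]$. Thus $x$ is the midpoint, where $u\ne0$.

On both sides of the edge, $\partial_1(u^1,u^2)=(2\cos\varepsilon,0)$ and $\partial_2u^2=\varepsilon$. So $\sigma$ is non-exceptional, and the south pole has a single preimage under $u/|u|$, of local degree $\pm1$. Hence $Q=\pm1$. ∎

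## 3. Block spins

In this section we show that block spins stay away from zero up to exponentially large scales, with an exponential bound on the probability of failure. Put

$$r(s)=\frac1{1+s}-s .$$

This function is decreasing, and it is positive for $0\le s<(\sqrt5-1)/2$.

**Proposition 3.1.** *Let $0<s_0<(\sqrt5-1)/2$ and $\varepsilon>0$. There are $T_0$ and $\beta_0$ with the following property. Let $\beta\ge\beta_0$, and let $T=e^{4\pi\beta\bar s}$ with $T\ge T_0$ and $\bar s\le s_0$. If $\mathcal H(\nu)\le9\beta$, then for every $x\in\mathbb R^2$,*

$$\mathbb E_\nu|m_T(x)|^2\ge r(\bar s)-\frac{\mathcal H(\nu)}{\pi e\beta}-\varepsilon . \tag{3.1}$$

*Consequently, for $a\ge0$,*

$$\mu\big(|m_T(x)|^2\le a\big)\le\exp\big(-\pi e\beta\,(r(\bar s)-a-\varepsilon)\big). \tag{3.2}$$

If the event in (3.2) has probability below $e^{-9\beta}$, then (3.2) holds because $\pi e<9$. Otherwise, apply (3.1) to $\mu$ conditioned on that event. It remains to prove (3.1).

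Throughout the section, $\mathcal H(\nu)\le9\beta$, the number $\delta>0$ is small, and $\beta$ is large depending on $\delta$. Constants $C$ may depend on $s_0$ but not on $\delta$. The arguments are the same for every centre $x$, so we write them for $x=0$.

### 3.1. Estimates on two scales

**Lemma 3.2.** *If $\tau\ge1$ and $t\ge\beta^4\tau$, then*

$$\mathbb E_\nu P_t|\nabla u|^2(x)\le\frac C\beta,\qquad \mathbb E_\nu P_t|\nabla m_\tau|^4(x)\le\frac C{(\beta\tau)^2}.$$

*Proof.* The first bound follows from Lemma 2.4 with $w=p_t$ and $\theta=\frac12$.

For the second, tile the plane by squares $B_j$ of side $\sqrt\tau$, and set

$$X_j=\frac\beta4\int_{B_j}|\nabla m_{\tau/2}|^2\le C\beta .$$

Lemma 2.4 gives $\mathbb E_\mu\exp\sum_{j\in J}X_j\le e^{C|J|}$ for every finite set $J$. Let $J$ contain each $j$ independently with probability $\pi_j$, where $\sum\pi_j<\infty$ and $\pi_j\le C\beta^{-3}$. Averaging over $J$ yields

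$$\mathbb E_\mu\prod_j\big(1+\pi_j(e^{X_j}-1)\big)\le e^{C\sum\pi_j}.$$

Since $\pi_jX_j^2\le1$, each factor is at least $e^{\pi_jX_j^2/4}$. By (2.6),

$$\mathbb E_\nu\sum_j\pi_jX_j^2\le36\beta+C\sum_j\pi_j . \tag{3.3}$$

Put $\gamma_j(y)=\tau\sup_{z\in B_j}p_{\tau/2}(y-z)$. Then $\sum_j\gamma_j\le C$ and $\int\gamma_j\le C\tau$. Moreover,

$$|\nabla m_\tau|^2\le P_{\tau/2}|\nabla m_{\tau/2}|^2\le\frac4{\beta\tau}\sum_j\gamma_jX_j .$$

By the Cauchy–Schwarz inequality,

$$(\beta\tau)^2P_t|\nabla m_\tau|^4(0)\le C\sum_j\omega_jX_j^2,\qquad \omega_j=P_t\gamma_j(0).$$

Here $\sum\omega_j\le C$ and $\omega_j\le C\tau/t\le C\beta^{-4}$. Apply (3.3) with $\pi_j=\beta\omega_j$. ∎

The next lemma is where the improved Gaussian domination enters.

**Lemma 3.3.** *If $\tau\ge e^{4\pi\delta\beta}$ and $t\ge\beta^4\tau$, there is a random variable $\mathcal R\ge0$ with $\mathbb E_\nu\mathcal R\le C\delta$ such that*

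$$4\pi\beta\tau\,P_t\Gamma_\tau(x)\le I-P_{t+\tau}(u\otimes u)(x)+\mathcal R\,I .$$

*Proof.* Let $Y=4\pi\beta\tau P_t\Gamma_\tau(0)$ and $w=p_t/p_t(0)$. Thus $w\le1$ and $\int w=2\pi t$. Fix a unit vector $v\in\mathbb R^3$, and put

$$W_v=v\cdot Wv,\qquad f=\sqrt{\beta w}\,\nabla(v\cdot m_\tau),\qquad \|f\|_2^2=\frac t{2\tau}\,v\cdot Yv .$$

Let $Z$ be an $\mathbb R^2$-valued white noise on the plane, and let $\mathcal KZ=\mathcal PP_\tau(\sqrt w\,Z)$. The operator $\mathcal K$ is a contraction on $L^2$. Almost surely, $P_\tau(\sqrt w\,Z)\in L^1\cap L^4$. Apply (2.5) to $g=\sqrt{\delta/\beta}\,P_\tau(\sqrt w\,Z)\otimes v$. This gives $\mathbb E_\mu\mathbb E_Ze^{\Phi(Z)}\le1$, where

$$\Phi(Z)=\sqrt\delta\,\langle Z,f\rangle-\frac\delta2\int W_v|\mathcal KZ|^2-e^{2\delta\beta}\|\mathcal KZ\|_4^4 .$$

For fixed $\sigma$, we use the variational lower bound of [BD] with a deterministic drift. In this case it is just the Cameron–Martin formula followed by Jensen's inequality:

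$$\log\mathbb E_Ze^{\Phi(Z)}\ge\mathbb E_Z\Phi(Z+\sqrt\delta f)-\frac\delta2\|f\|_2^2 .$$

Set $\varrho(y)=\mathbb E_Z|\mathcal KZ(y)|^2$. Since $W_v\le14$, the right-hand side is at least

$$\frac\delta2\Big((1-14\delta)\|f\|_2^2-\int W_v\varrho\Big)-Ce^{2\delta\beta}\big(\|\varrho\|_2^2+\|\mathcal Kf\|_4^4\big). \tag{3.4}$$

We have $\varrho=w*K_\tau$, where $K_\tau$ is the squared Hilbert–Schmidt norm of the matrix kernel of $\mathcal PP_\tau$. This function satisfies

$$\int K_\tau=\frac1{4\pi\tau},\qquad K_\tau(y)=\tau^{-2}K_1(y/\sqrt\tau),\qquad K_1(y)\le C(1+|y|)^{-4}.$$

In particular, $K_1$ has a finite first moment. Therefore

$$\Big\|\frac{2\tau}t\varrho-p_t\Big\|_1\le C\sqrt{\tau/t},\qquad \|\varrho\|_2^2\le\frac{Ct}{\tau^2}.$$

Since $|f|\le C\sqrt{\beta w/\tau}$, we also have $\|\mathcal Kf\|_4^4\le C\beta^2t/\tau^2$. Using $\tau\ge e^{4\pi\delta\beta}$, we find that (3.4) is at least $\frac{\delta t}{4\tau}E_v$, where

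$$E_v=(1-14\delta)\,v\cdot Yv-P_tW_v(0)-\delta .$$

Hence $\mathbb E_\mu\exp(\frac{\delta t}{4\tau}(E_v)_+)\le2$. By (2.6), $\mathbb E_\nu(E_v)_+\le C\delta^{-1}\beta^{-3}$.

Let $\mathsf R=Y-I+P_{t+\tau}(u\otimes u)(0)$. Since $\|p_{t+\tau}-p_t\|_1\le C\tau/t$,

$$v\cdot\mathsf Rv\le(E_v)_++14\delta\operatorname{tr}Y+3\delta+4P_t|\nabla u|(0).$$

Take the maximum over a $\delta$-net of $S^2$ with $O(\delta^{-2})$ points. It differs from the largest eigenvalue of $\mathsf R$ by at most $C\delta(1+\operatorname{tr}Y)$. Lemma 3.2 gives $\mathbb E_\nu\operatorname{tr}Y\le C$ and $\mathbb E_\nu P_t|\nabla u|\le C\beta^{-1/2}$. The lemma follows. ∎

### 3.2. Proof of Proposition 3.1

**Step 1: small scales.** Suppose that $\bar s\le3\delta$. The right-hand side of (2.1) has type $(\frac1{2\pi e}+\frac1{\pi T},\,4+6\delta\beta)$. Lemma 2.4 with $\theta=1-\sqrt\delta$ gives

$$\mathbb E_\nu\big(1-|m_T(0)|^2\big)\le\frac{\mathcal H(\nu)}{\pi e\beta}+C\sqrt\delta+\frac CT .$$

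Since $r\le1$, this proves (3.1) for small $\delta$ and large $T_0$. From now on, $\bar s>3\delta$.

**Step 2: martingales in the scale.** Let $\sigma$ have law $\nu$, and let $\mathsf b$ be an independent planar Brownian motion started at $0$. Write $\mathbf E$ for the joint expectation. For $0\le s\le\bar s$ and $t=e^{4\pi\beta s}$, define

$$M_s=m_t(\mathsf b_{T-t}),\qquad N_s=P_t(u\otimes u)(\mathsf b_{T-t}),\qquad \Sigma_s=4\pi\beta t\,\Gamma_t(\mathsf b_{T-t}).$$

Let $\mathcal G_s$ be generated by $\sigma$ and by $\mathsf b$ up to time $T-t$. As $s$ decreases, $M$ and $N$ are bounded continuous martingales, and $M$ has covariation $\Sigma_s|ds|$. Note that $0\le N_s\le I$.

By (2.1) and Lemma 3.2, for $0\le s\le\bar s-\delta$,

$$\mathbf E(1-\operatorname{tr}N_s)\le\mathbf E(1-|M_0|^2)\le\frac C\beta,\qquad \mathbf E|\Sigma_s|^2\le C . \tag{3.5}$$

In particular, $\mathbf E|M_s-M_{s'}|^2\le C|s-s'|$ on this range.

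Below, $\mathcal R$ denotes a non-negative random variable with $\mathbf E\mathcal R\le C\delta$, which may change from line to line. By the Markov property and Lemma 3.3,

$$\mathbf E[\Sigma_{s'}\mid\mathcal G_s]\le I-N_s+\mathcal RI\qquad(\delta\le s'\le s-\delta). \tag{3.6}$$

We also have the identity

$$N_s-M_s\otimes M_s=\mathbf E[N_0-M_0\otimes M_0\mid\mathcal G_s]+\int_0^s\mathbf E[\Sigma_{s'}\mid\mathcal G_s]\,ds' .$$

The first term on the right is positive semidefinite, and its expected trace is at most $C/\beta$. In the integral, use (3.6) where it applies, and use (3.5) on the remaining set, which has length at most $2\delta$. The right-hand side is then at most $s(I-N_s)+\mathcal RI$. Thus

$$(1+s)N_s\le M_s\otimes M_s+(s+\mathcal R)I\qquad(0\le s\le\bar s-\delta). \tag{3.7}$$

**Step 3: a maximum principle.** For $\delta\le s\le\bar s-2\delta$, write $r=r(s)\ge r(s_0)>0$ and set

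$$z_s=(r-|M_s|^2)_+,\qquad F(s)=\mathbf Ez_s^3 .$$

By (3.5), $F(\delta)\le\mathbf E(1-|M_\delta|^2)\le C\delta$. Itô's formula gives

$$F'(s)=\mathbf E\big[3z_s^2\,(r'+\operatorname{tr}\Sigma_s)-12z_s\,M_s\cdot\Sigma_sM_s\big].$$

Since $z_s\le r$, we have $12z_s\ge3z_s^2/r$. Hence

$$F'(s)\le\mathbf E\big[3z_s^2r'+\mathsf A(M_s):\Sigma_s\big],\qquad \mathsf A(y)=3(r-|y|^2)_+^2\Big(I-\frac{y\otimes y}r\Big).$$

The matrix $\mathsf A(y)$ is positive semidefinite, bounded, and Lipschitz in $y$. We use, in order, (3.5), (3.6), the martingale property of $N$, and (3.5) again:

$$\begin{aligned}
\mathbf E[\mathsf A(M_s):\Sigma_s]&\le\mathbf E[\mathsf A(M_{s+\delta}):\Sigma_s]+C\sqrt\delta\\
&\le\mathbf E[\mathsf A(M_{s+\delta}):(I-N_{s+\delta})]+C\sqrt\delta\\
&=\mathbf E[\mathsf A(M_{s+\delta}):(I-N_s)]+C\sqrt\delta\\
&\le\mathbf E[\mathsf A(M_s):(I-N_s)]+C\sqrt\delta .
\end{aligned}$$

On the event $|M_s|^2\le r$, the bound (3.7) gives

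$$\begin{aligned}
\Big(I-\frac{M_s\otimes M_s}r\Big):(I-N_s)&=(1-\operatorname{tr}N_s)+1+\frac{z_s}r+\frac{M_s\cdot N_sM_s}r\\
&\le1+\frac{r+s}{1+s}+\frac{z_s}r+\mathcal R .
\end{aligned}$$

The function $r$ was chosen so that $r'=-1-\frac{r+s}{1+s}$. We conclude that $F'\le3F/r(s_0)+C\sqrt\delta$. By Gronwall's inequality, $F(\bar s-2\delta)\le C\sqrt\delta$. Therefore

$$\mathbf E|M_{\bar s-2\delta}|^2\ge r(\bar s)-C\delta^{1/6}.$$

**Step 4: the last scales.** With $t=Te^{-8\pi\delta\beta}$, we have

$$\mathbb E_\nu|m_T(0)|^2=\mathbf E|M_{\bar s-2\delta}|^2-\mathbb E_\nu V_{t,T}(0).$$

The form $V_{t,T}(0)$ has type $(\frac1{2\pi e},4\delta\beta)$. By Lemma 2.4 with $\theta=1-\sqrt\delta$, its expectation is at most $\mathcal H(\nu)/(\pi e\beta)+C\sqrt\delta$. Choosing $\delta$ small proves (3.1). ∎

## 4. Exponential rate

In this section we prove Theorem 1.1. The bounds on $S_*$ were obtained in Lemma 2.6.

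### 4.1. Upper bound

We show that

$$\limsup_{\beta\to\infty}\frac1\beta\log\overline\chi(\beta)\le-S_* . \tag{4.1}$$

For each $\beta$, choose a sequence of volumes along which $\chi_L\to\overline\chi$ and $\mu_L$ converges to a periodic state $\mu$. Along this sequence, define the seminorm

$$\|A\|_*=\limsup_LL^{-1}\|A\|_{L^2(\mu_L)} .$$

Thus $\overline\chi=\|Q\|_*^2$.

**Step 1: the smoothed charge.** Let $\eta=10^{-2}$. Fix a smooth, radial, compactly supported probability density $\psi$ with $\|\psi-p_1\|_1\le\eta$. Let $\tilde m_t$ be the convolution of $u$ with $t^{-1}\psi(\cdot/\sqrt t)$. Then $|\tilde m_t-m_t|\le\eta$. For $t\ge1$, the value $\tilde m_t(x)$ depends only on the spins within distance $C\sqrt t$ of $x$.

Let $\omega_0$ be the pullback of the normalized area form of $S^2$ by $y\mapsto y/|y|$. Let $\omega$ be $\omega_0$ multiplied by a smooth radial function that vanishes near $0$ and equals $1$ for $|y|\ge\eta$. Then $d\omega=\rho(y)\,dy$, where $\rho$ is supported in $\{|y|\le\eta\}$.

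Define $Q_t=\int\tilde m_t^*\omega$, where the integral is over the continuous torus. This observable is odd. By Stokes' theorem,

$$\partial_tQ_t=\int\rho(\tilde m_t)\det(\partial_t\tilde m_t,\partial_1\tilde m_t,\partial_2\tilde m_t)\,dx .$$

The integrand is a continuous local function of $\sigma$, bounded by $Ct^{-2}\mathbf 1_{\{|m_t(x)|\le2\eta\}}$. The density of $Q_t$ itself is bounded by $C/t$. Split both integrals into squares of side $2$ and apply Lemma 2.5 with $R\le C\sqrt t$. By Minkowski's inequality and dominated convergence, for $1\le t_0\le T$,

$$\|Q_{t_0}\|_*\le CT^{-1/2}+C\int_{t_0}^T\Big(\frac1t\sup_x\mu\big(|m_t(x)|\le2\eta\big)\Big)^{1/2}\frac{dt}t . \tag{4.2}$$

Apply Proposition 3.1 with $s_0=0.6$ and $\varepsilon=10^{-3}$. Fix $t_0=\max(T_0,200)$, and take $T=e^{4\pi s_0\beta}\ge e^{7.53\beta}$. For $s\ge0$, the arithmetic–geometric mean inequality gives

$$4\pi s+\pi e\,r(s)=\pi\Big((4-e)(1+s)+\frac e{1+s}-(4-e)\Big)\ge\pi\big(2\sqrt{e(4-e)}-4+e\big)>7.69 .$$

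By (3.2), the quantity under the square root in (4.2) is therefore at most $e^{-7.6\beta}$. Hence, for large $\beta$,

$$\|Q_{t_0}\|_*^2\le e^{-7.5\beta}. \tag{4.3}$$

**Step 2: local charges.** Let $u_\theta=(1-\theta)u+\theta\tilde m_{t_0}$. For a lattice site $x$, define

$$n_x=\int_{x+[0,1]^2}\Big(u^*(\omega_0-\omega)-\int_0^1\rho(u_\theta)\det(\tilde m_{t_0}-u,\partial_1u_\theta,\partial_2u_\theta)\,d\theta\,dy\Big).$$

The homotopy formula gives

$$Q-Q_{t_0}=\sum_xn_x,$$

both for non-exceptional configurations on the torus and for $\sigma\in\mathcal F$.

The $n_x$ are uniformly bounded, because a spherical triangle has area at most $2\pi$. There are constants $R_1\in\mathbb N$ and $\eta_1>0$ with two properties. First, $n_x$ depends only on the spins in $x+\Lambda_{R_1}$. Second, $n_x=0$ if the action in $x+\Lambda_{R_1}$ is at most $\eta_1$, since then $|u_\theta|>\frac12$ on the unit square at $x$.

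We claim that

$$\sigma\in\mathcal F,\quad S(\sigma)<S_*\quad\Longrightarrow\quad\sum_xn_x=0 . \tag{4.4}$$

Indeed, $Q(\sigma)=0$ by the definition of $S_*$. For $t\ge200$, the bounds (2.1) and (2.2) give

$$1-|m_t|^2\le\Big(\frac1{2\pi e}+\frac1{\pi t}\Big)\cdot2\cdot6.59<0.8 .$$

Thus $|\tilde m_t|>\eta$ everywhere, and $Q_t$ is the degree of $\tilde m_t/|\tilde m_t|$. This degree is constant for $t\ge t_0$. It vanishes for large $t$, because $\tilde m_t$ converges uniformly to a constant unit vector. This proves (4.4).

**Step 3: removing neutral clusters.** Fix $0<\varepsilon<S_*/2$. In this step distances are measured in $|\cdot|_\infty$, and $R_2=R_2(\varepsilon)$ is a large integer chosen below.

Call a site $x$ *charged* if $n_x\ne0$. A non-empty set $G$ of charged sites is a *neutral cluster* if

- $\sum_{x\in G}n_x=0$;
- $\operatorname{diam}G\le R_2$;
- no other charged site lies within distance $\operatorname{diam}G$ of $G$.

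By the last condition, two neutral clusters that meet are nested. Their union is therefore a disjoint union of neutral clusters.

Put $\tilde n_x=0$ if $x$ belongs to a neutral cluster, and $\tilde n_x=n_x$ otherwise. Then $\sum\tilde n_x=Q-Q_{t_0}$. Also, $\tilde n_x$ depends only on the spins within distance $2R_2+R_1$ of $x$. We claim that, for large $L$,

$$\tilde n_x=0\quad\text{if the action in }x+\Lambda_{4R_2}\text{ is at most }S_*-\varepsilon . \tag{4.5}$$

To prove this, use coordinates centred at $x$, and let $\gamma=\gamma(\varepsilon)>0$ be small. Consider the annuli $\{D\le|y|_\infty\le16D\}$ with $D=16^jR_1$ and $0\le j\le14/\gamma$. Choose $R_2$ at least four times the largest of these $D$. Each edge lies in at most two of the annuli, so one of them has action at most $\gamma$. Fix the corresponding $D$. If $\gamma\le\eta_1$, there are no charged sites with $2D\le|y|_\infty\le15D$.

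There is an integer $D'\in[3D,4D]$ such that the square contour $\partial\Lambda_{D'}$ has action at most $\gamma/D$. By the Cauchy–Schwarz inequality, $u$ stays within $C\sqrt\gamma$ of a unit vector $\mathbf n$ on this contour. Define $\sigma'=\sigma$ on $\Lambda_{D'}$. Outside $\Lambda_{D'}$, let $\sigma'_y$ be the normalization of

$$\mathbf n+\Big(2-\frac{|y|_\infty}{D'}\Big)_+\Big(u\big(D'y/|y|_\infty\big)-\mathbf n\Big).$$

Only $O(D^2)$ exterior edges have a non-zero gradient. Each such gradient is at most $C\sqrt\gamma/D$, plus a constant times the gradients on the contour edges near its radial projection. Each contour edge is used $O(D)$ times. So the exterior action is at most $C\gamma$.

For small $\gamma$, it follows that $\sigma'\in\mathcal F$ and $S(\sigma')<S_*$. Moreover, the action of $\sigma'$ in $\{|y|_\infty\ge D\}$ is at most $\eta_1$. Hence $n_y(\sigma')=n_y(\sigma)$ for $y\in\Lambda_{2D}$, and $n_y(\sigma')=0$ elsewhere.

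By (4.4), the charged sites of $\sigma$ in $\Lambda_{2D}$ have total charge zero. They form a set of diameter at most $4D\le R_2$, at distance more than $13D$ from all other charged sites. If $x$ is charged, this set is a neutral cluster containing $x$. This proves (4.5).

**Step 4: conclusion.** The observable $Q-Q_{t_0}$ is odd. Apply Lemma 2.5 with $q=\sum_{x\in\{0,1\}^2}\tilde n_x$. By (4.5), $q$ vanishes outside the closed local event that the action in $\Lambda_{4R_2+1}$ is at least $S_*-\varepsilon$.

By Lemma 2.4 with $w=\mathbf 1_{\Lambda_{4R_2+2}}$ and $\theta$ close to $1$, this event has $\mu$-probability at most $C_\varepsilon e^{-(S_*-2\varepsilon)\beta}$. Therefore

$$\|Q-Q_{t_0}\|_*^2\le C_\varepsilon e^{-(S_*-2\varepsilon)\beta}.$$

Together with (4.3) and $S_*<7.5$, this proves (4.1).

### 4.2. Lower bound

We show that

$$\liminf_{\beta\to\infty}\frac1\beta\log\underline\chi(\beta)\ge-S_* . \tag{4.6}$$

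Fix $\varepsilon>0$. Choose $\sigma^*\in\mathcal F$ with $Q(\sigma^*)\ne0$ and $S(\sigma^*)\le S_*+\varepsilon$. Choose $R$ such that $\sigma^*$ equals a constant $\mathbf n$ outside $\Lambda_{R-2}$.

For large $L$, the torus contains $c_\varepsilon L^2$ disjoint translates $B$ of $\Lambda_R$ by vectors in $2\mathbb Z^2$. Let $\mathcal A$ be the $\sigma$-algebra generated by all spins except those in the interiors of these boxes. Let $Q_B$ be the contribution to $Q$ of the triangles in $B$. Given $\mathcal A$, the $Q_B$ are independent and the rest of $Q$ is fixed. Hence

$$\mathbb E_{\mu_L}Q^2\ge\sum_B\mathbb E_{\mu_L}\operatorname{Var}(Q_B\mid\mathcal A). \tag{4.7}$$

Let $\gamma>0$ be small depending on $\sigma^*$ and $\varepsilon$. Lemma 2.1, with (2.3) on a single edge and $h\to0$, gives $\mathbb E_{\mu_L}|\nabla_\ell\sigma|^2\le3/\beta$. So for large $\beta$, with probability at least $\frac12$, all spins on $\partial B$ are within $\gamma$ of one unit vector. By rotation invariance, we may take that vector to be $\mathbf n$.

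On this event, consider two sets of interior configurations.

- Let $\mathcal N_0$ consist of those within $\gamma$ of $\mathbf n$ at every site. On $\mathcal N_0$, the action in $B$ is at most $\varepsilon$, and $|Q_B|\le\frac14$.
- Let $\mathcal N_1$ consist of those within $\gamma$ of the translate of $\sigma^*$ at every site. On $\mathcal N_1$, the action in $B$ is at most $S_*+2\varepsilon$, and $|Q_B-Q(\sigma^*)|\le\frac14$.

The bounds on $Q_B$ hold by continuity at non-exceptional configurations.

The conditional partition function is at most $1$. The conditional probabilities of $\mathcal N_0$ and $\mathcal N_1$ are therefore at least $c_\varepsilon e^{-\varepsilon\beta}$ and $c_\varepsilon e^{-(S_*+2\varepsilon)\beta}$. The values of $Q_B$ on the two sets differ by at least $\frac12$. Thus

$$\operatorname{Var}(Q_B\mid\mathcal A)\ge c_\varepsilon e^{-(S_*+3\varepsilon)\beta}$$

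with probability at least $\frac12$. Now (4.7) gives (4.6), and the proof of Theorem 1.1 is complete. ∎

## 5. Continuum limit

Finally, we prove Theorem 1.2. Let $G(x)=\mathbb E_\mu[\sigma_0\cdot\sigma_x]$. A periodic state has the symmetries of the lattice and is reflection positive through sites and through edges [FILS]. Its transfer operator is therefore a positive contraction, and

$$G(n,0)=\int_{[0,1]}\lambda^n\,d\varsigma(\lambda)\qquad(n\ge0)$$

for a probability measure $\varsigma$. The Cauchy–Schwarz inequality gives $|G(n,j)|\le G(n,0)$. It follows that the limit defining $\xi$ exists and that $|G(x)|\le e^{-|x|_\infty/\xi}$.

The block spin $m_T(0)$ is a convex combination of spins with weights at most $C/T$. Hence

$$\mathbb E_\mu|m_T(0)|^2\le\frac CT\sum_x|G(x)|\le\frac{C(1+\xi^2)}T .$$

Fix $0<s_0<(\sqrt5-1)/2$, and take $T=e^{4\pi s_0\beta}$. By (3.1) with $\nu=\mu$, the left-hand side is at least $r(s_0)/2$ for large $\beta$. Letting $s_0$ increase to $(\sqrt5-1)/2$, we obtain

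$$\liminf_{\beta\to\infty}\frac1\beta\log\xi^2\ge2\pi(\sqrt5-1)>7.76 .$$

Combining this with (4.6) and $S_*<6.59$ proves Theorem 1.2. ∎
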